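```latex
\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\AGL}{AGL}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Iso}{Iso}
\DeclareMathOperator{\cl}{cl}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\C}{\mathcal{C}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\phi}{\varphi}

\begin{document}

\title{Linear groups acting on truth tables}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{affine equivalence, Boolean function, code equivalence, adjoint ring}

\begin{abstract}
Functions on a finite vector space are commonly classified up to an affine
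change of variables. For tables of length $N$, exhaustive search decides
equivalence in time $N^{O(\log N)}$. In every fixed characteristic we give a
deterministic algorithm with worst-case running time
$N^{O((\log N)^{1-\varepsilon})}$, where $\varepsilon>0$ is an absolute
constant. It applies to arbitrary functions and to any prescribed group of
substitutions, and it constructs all equivalences. The method combines rings of
adjoints with inverse theorems from additive combinatorics. We also give
applications to linear codes and to the CCZ-equivalence of vectorial Boolean
functions.
\end{abstract}

\maketitle

\section{Introduction}

Many finite objects are best viewed as functions on a vector space with no
preferred coordinates. Boolean functions and the substitution boxes of block
ciphers are compared under affine substitutions, and a linear code is, up to
equivalence, a multiset of projective points. In each case a group $H$ acts on
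a set $X$, and for functions $f,g$ on $X$ one wants the {\em transporter}
\[
 \Iso_H(f,g)=\{h\in H\colon f(x)=g(x^h)\text{ for all }x\in X\}.
\]
This is empty or a coset, and to {\em construct} it is to give a representative
and generators for the subgroup.

If $X=\F_p^n$, then the tables have length $N=p^n$, and trying every affine
substitution costs $p^{O(n^2)}=N^{O(\log N)}$. For Boolean functions, and
substitutions that merely permute and negate variables, Luks achieved
polynomial time \cite{Luks99}. For general substitutions there are fast methods
for typical inputs \cite{BDBP,Dinur}, but we know of no worst-case bound of the
form $N^{o(\log N)}$. The general methods of Luks \cite{Luks82} and Babai
\cite{Babai} do not supply one, as they enumerate the elements of a primitive
affine group. The corresponding barrier for bilinear maps was broken by Sun
\cite{Sun}, and Qiao and Zhang have recently given a $q^{O(n)}$ algorithm for
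$3$-tensors over $\F_q$ and a polynomial-time isomorphism test for groups (see
\cite[Section 1]{ZWZ}). An arbitrary function, however, can have degree as
large as $n(p-1)$. Our purpose is to break the barrier with no assumption on
the functions.

\begin{thm}\label{thm:main1}
There is an absolute constant $\varepsilon>0$ with the following property. For
each fixed prime $p$ there is a deterministic algorithm that, given the tables
of functions $f,g$ on $\F_p^n$ and generators for $H\leq\AGL(n,p)$, constructs
$\Iso_H(f,g)$ in time $p^{O(n^{2-\varepsilon})}$.
\end{thm}

Since $\AGL(n,p)\leq\GL(n+1,p)$, this is a consequence of the next result,
which is better suited to recursion.

\begin{thm}\label{thm:main2}
The same bound holds for functions on any set $X$ with $|X|\leq p^n$, and any
permutation group $H$ on $X$ of order at most $p^{n^2}$ that is given with a
homomorphism $H\to\GL(n,p)$ whose kernel is a $p$-group.
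\end{thm}

One step of our algorithm uses an idea of Brooksbank and Wilson \cite{BW}. The group
preserving a bilinear map acts on its ring of adjoints. Using the radical and
the simple factors of that ring, one cuts down the ambient group before
enumerating an orbit. An arbitrary function has no evident adjoints, but we
attach to it canonical lists of tuples of vectors, and of linear relations that
hold only {\em approximately}. Each relation does have a ring of adjoints, from
which we compute its stabiliser. The central result (Theorem~\ref{thm:core}) is
that, for large classical groups, either some list cuts down the group by much
more than it costs, or the orbit of the function is already short.

Several other ideas are borrowed. The recursion on blocks is that of
\cite{Luks82}. The use of local transporters and of high-dimensional
Weisfeiler--Leman refinement follows \cite{Babai}. Section~\ref{sec:core} is
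modelled on the model theory of structures with few types \cite{CH}, and is
made quantitative by the theorems of Gowers, Green, Manners and Tao
\cite{GGMT1,GGMT2}. Through \cite{Collins,Liebeck} we depend on the
classification of finite simple groups.

Section~\ref{sec:fund} fixes conventions and collects the additive tools.
Section~\ref{sec:classical} concerns classical groups and their adjoint rings,
and Section~\ref{sec:core} proves the central result. In
Section~\ref{sec:radical} we lift it through a normal $p$-subgroup and prove
Theorem~\ref{thm:main2}. The last section gives applications.

\section{Transporters, reductions and approximate subspaces}\label{sec:fund}

Fix $p$. Logarithms are to base $p$, dimensions are over $\F_p$, and implied
constants may depend on $p$. We take $n$ sufficiently large, and put
\[
 R=\lceil n^{\varepsilon}\rceil .
\]
The letters $a,b$, as exponents of $R$, denote absolute non-negative integer
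constants. A quantity is {\em small} if it is at most $R^c$ for an absolute
constant $c$, which may depend on $a$ and $b$. An orbit, index or list is
{\em short} if its size is at most $p^{ns}$ with $s$ small. Only finitely many
exponents $c$ occur, and none depends on $\varepsilon$. We choose $\varepsilon$
last, so that all small quantities are at most $n^{1/10}$. A computation is
{\em feasible} if it takes time $p^{O(n^2/R)}$. We use freely the deterministic
polynomial-time algorithms for permutation groups \cite{Seress,KaL}.

\subsection{Reductions}
We write $\Iso_H(x,x')$ for the transporter in any $H$-set. Suppose
$P\trianglelefteq H$, and that $P$-transporters can be constructed. If $x^H$
consists of at most $m$ orbits of $P$, then $\Iso_H(x,x')$ can be constructed
at a cost polynomial in $m$. One lists these orbits, forms Schreier generators
for the stabiliser of $x^P$, corrects each by an element of $P$, and adjoins
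$P_x$. At the same cost one detects that there are more than $m$ orbits. We
call this the {\em orbit algorithm}.

A {\em $b$-reduction} of $\Iso_H(x,x')$ is a list, possibly empty, of cosets
$H_ih_i\subseteq H$ that cover it and satisfy
\begin{equation}\label{eq:reduction}
 \sum_i|H_i|^{1/R}\leq p^{-nR^b}|H|^{1/R}.
\end{equation}
Reductions pull back along epimorphisms. They also permit passage to a subgroup
$H_0$ of short index. Indeed, the part of the transporter in $H_0h$ is
$\Iso_{H_0}(x,(x')^{h^{-1}})h$. If $|H:H_0|\leq p^{nR^a}$ and $b'>\max(a,b)$,
then $b'$-reductions of these parts together form a $b$-reduction of the whole.

\subsection{Approximate subspaces}
Let $G$ be a nonempty subset of a finite $\F_p$-space $Y$, and let $t\geq1$. A
subspace $U$ is {\em $t$-close} to $G$ if, for some $u\in Y$,
\[
 |G\cap(u+U)|\geq p^{-t}\max(|G|,|U|).
\]
The {\em energy} of $G$ is the number of solutions of $x_1-x_2=x_3-x_4$ in $G$;
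it is at least $|G|^4/|G+G|$. For real $\phi$ on $Y$, the Gowers norm is given by
\[
 \|\phi\|_{U^3}^8=\E_{x,h_1,h_2,h_3}\prod_{c\in\{0,1\}^3}
 \phi(x+c_1h_1+c_2h_2+c_3h_3).
\]
Put $\zeta=e^{2\pi i/p}$. We quote three results.

\begin{thm}\label{thm:additive}
\begin{enumerate}[(i)]
\item If $|B+A|\leq p^t|B|$, then the $j$-fold sumset has $|jA|\leq p^{jt}|B|$.
\item If $G$ has energy at least $p^{-t}|G|^3$, then some subspace is
$O(t)$-close to $G$.
\item If $\phi\colon Y\to[-1,1]$ and $\|\phi\|_{U^3}\geq p^{-t}$, then
$|\E\,\phi\,\z^{}\kern0pt\zeta^{Q}|\geq p^{-O(t)}$ for some polynomial
$Q\colon Y\to\F_p$ of degree at most $2$.
\end{enumerate}
\end{thm}

Part (i) is Pl\"unnecke's inequality \cite{TV}. Part (ii) combines the
Balog--Szemer\'edi--Gowers theorem \cite{TV} with the polynomial Freiman--Ruzsa
theorem. The latter, and part (iii), are in \cite{GGMT1} for $p=2$ and in
\cite{GGMT2} for odd $p$. We find the subspaces in (ii) by pairwise independent
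sampling, as in \cite{GL}.

\begin{lemma}\label{lem:list}
At most $|Y|^{O(t)}$ subspaces are $t$-close to $G$, and they can be listed in
time $|Y|^{O(t)}$.
\end{lemma}

\begin{proof}
Let $u+U$ be as in the definition, and let $T$ be spanned by random
$u_1,\dots,u_r\in U$. For $x\in u+U$, the points $x-\sum_{i\in I}u_i$ with
$I\neq\emptyset$ are uniform and pairwise independent in $u+U$. By Chebyshev's
inequality, for some $r=O(t)$ and some $T$, the set $(G\cap(u+U))+T$ misses at
most $|U|/20$ points of $u+U$.

Next take a random linear map $\pi\colon Y\to\F_p^{r'}$ vanishing on $U$, and
put $G'=\{x\in G\colon x\pi=u\pi\}$. On average $G'$ has at most $p^{t-r'}|U|$
points outside $u+U$. So, for some $r'=O(t)$ and some $\pi$, the set $G''=G'+T$
differs from $u+U$ in at most $|U|/10$ points. Then
$U=\{v\colon |G''\cap(G''+v)|>|G''|/2\}$. Try all $u,u_1,\dots,u_r\in Y$ and
all $\pi$, and keep the results that are $t$-close subspaces.
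\end{proof}

\section{Classical groups and adjoints}\label{sec:classical}

By a {\em classical group} we mean $\mathrm{SL}(W)$, $\mathrm{SU}(W)$,
$\Omega(W)$ or, for odd $p$, $\mathrm{Sp}(W)$, over a finite field of
characteristic $p$. All forms and polar forms are nondegenerate. The {\em degree}
is the dimension of $W$ over its own field.

\subsection{Frames}
A {\em frame} is a direct product $L=L_1\times\dots\times L_m$, $m\geq0$, of
classical groups on spaces $W_i$, where $\sum\dim W_i\leq n$ and each degree is
at least $n/R^2-s$ with $s$ small. In particular the degrees exceed $n/R^3$,
while $m$ and the dimensions of the fields are at most $R^3$. Put
\[
 \W=\bigoplus_i(W_i\oplus W_i^*),\qquad \C=\End_{\F_pL}(\W).
\]
The $W_i$ and $W_i^*$ are the {\em summands}. Note that $\dim\C$ is small.

Choose decompositions $W_i=T_i\oplus W_i'$ over the respective fields,
orthogonal when there is a form. The product $L'$ of the classical groups of
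the $W_i'$, acting trivially on the $T_i$, is a {\em natural subgroup}. Its
{\em defect} is $t=2\sum\dim T_i=\dim C_{\W}(L')$. We only use defects at most
$n/R^4$, and if $t$ is small then $L'$ is again a frame. The following facts are
standard \cite[Chapter 2]{KL}, the last being a form of Witt's theorem.
\begin{enumerate}[(N1)]
\item $L'$ is the pointwise stabiliser of $t$ vectors, each lying in a summand.
Hence $|L:L'|\leq p^{nt}$.
\item Each summand $W$ is the direct sum of $C_W(L')$ and the irreducible
$\F_pL'$-module $[W,L']$. So an $L'$-submodule of $W$ lies in the first or
contains the second. For summands $W,W'$, every $L'$-homomorphism
$[W,L']\to[W',L']$ is the restriction of an element of $\C$.
\item Vectors of $W\setminus C_W(L')$ that lie in one $L$-orbit, and have the
same projection to $C_W(L')$, lie in one $L'$-orbit.
\end{enumerate}

\begin{lemma}\label{lem:index}
If $1\leq s\leq n/R^{11}$, then every subgroup $B$ of index at most $p^{ns}$ in
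a frame $L$ contains a natural subgroup of defect at most $R^7s$.
\end{lemma}

\begin{proof}
There is an absolute $c>0$ such that the following hold in a classical group of
large degree $d$ with natural field $\F_q$. A proper irreducible subgroup has
index at least $q^{cd^2}$; this follows from Aschbacher's theorem and
\cite[Sections 4, 5]{Liebeck}. A reducible subgroup lies in a subspace
stabiliser that, for some $j\geq1$, has index at least $q^{cjd}$ and contains a
natural subgroup of degree at least $d-2j$. (In the presence of a form, take an
invariant subspace of least degree $j$. It is nondegenerate, totally singular,
or a nonsingular point, and its stabiliser is described in
\cite[Section 4.1]{KL}.)

Consider $B\cap L_i$, where $L_i$ has degree $d$. If it is proper, it is
reducible. Intersect it with the natural subgroup just described; this divides
the index by at least $q^{cjd}$. Repeat for as long as the subgroup is proper
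and the degree is at least $d/2$. The total loss of $\F_p$-dimension is at most
$4ns/(cd)=O(R^3s)<d/2$. So the process ends with a natural subgroup of $L_i$
contained in $B$. Now sum over at most $R^3$ factors.
\end{proof}

A group is {\em framed} if it is given with an epimorphism onto a frame whose
kernel is a $p$-group. Let $H$ be as in Theorem~\ref{thm:main2}, acting on
$V=\F_p^n$. A composition factor $S$ of $V$ is {\em thin} if the induced group
satisfies $1<|H^S|\leq p^{(n/R)\dim S}$.

\begin{lemma}\label{lem:frame}
If $V$ has no thin factor, then one can feasibly construct a framed subgroup of
$H$ with kernel $O_p(H)$ and index at most $p^{nR}$.
\end{lemma}

\begin{proof}
The group $G=H/O_p(H)$ acts faithfully on the sum of the composition factors of
$V$. By Collins's modular Jordan theorem \cite{Collins}, $G$ has a normal
subgroup $AE_p$ of index at most $n^4(n+2)!$, where $A$ is an abelian $p'$-group
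and $E_p$ is the product of the components of Lie type in characteristic $p$.
An abelian $p'$-subgroup of $\GL(d,p)$ has order at most $p^d$, so
$|A|\leq p^n$. Write $E_p=EE'$, where $E$ is the product of the linear, unitary,
symplectic and orthogonal components of degree at least $n/R^2$, and $E'$ is the
product of the others.

For such a component of degree $d$, every nontrivial absolutely irreducible
module of dimension less than $d^2/3$ is natural up to an automorphism
\cite[Proposition 5.4.11]{KL}. As $(n/R^2)^2>3n$, each nontrivial constituent
for $E$ is therefore a natural module for a single component. So $E$ is a direct
product of the corresponding matrix groups, on spaces of total dimension at most $n$.

Let $S$ be a nontrivial composition factor. It is not thin, so $\dim S>n/R$.
Each simple factor of $E'$ has Lie rank at most $n/R^2$. A cyclic torus in it
therefore supplies a $p'$-element whose order is at least the $(cR^2/n)$-th power
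of the order of the factor, with $c>0$ absolute. Lifts of these elements generate,
with the centre, an abelian $p'$-subgroup of $(E')^S$. Hence
$\log|(E')^S|=O((n/R^2)\dim S)$. If $E$ acted trivially on $S$, then $S$ would be
thin. Thus, by Clifford's theorem, $S$ is a sum of at most $R^2$ natural modules
for $E$. Since $E'$ centralises $E$, we get $|(E')^S|\leq p^{R^6}$. There are at
most $R$ such factors $S$, so $\log|G:E|=O(n\log n)$.

For $p=2$, replace each symplectic factor by an orthogonal subgroup, at a total
cost in index of $p^{O(n)}$. Now take the preimage in $H$. Components are
constructed by \cite{KaL}, and the modules, fields and forms by linear algebra.
\end{proof}

\subsection{An algorithm to transport linear relations}
Evaluation gives $\W$ a nondegenerate symmetric $L$-invariant form. Let $*$ be
its adjoint involution. The ring of adjoints, in the sense of \cite{BW}, of the
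system of all $L$-invariant bilinear forms on $\W$ is
$\mathcal{A}=\End_{\C}(\W)$. For a linear relation $U\leq\W^2$, define the
$*$-subring
\[
 A(U)=\{x\in\mathcal{A}\colon Ux\leq U,\ Ux^*\leq U\}.
\]
The next argument follows \cite{BWisom,IQ}, which treat odd characteristic.
Our generous time bound lets us include $p=2$.

\begin{prop}\label{prop:adjoint}
For subspaces $U,U'\leq\W^2$, one can construct $\Iso_L(U,U')$ in time $p^{O(n)}$.
\end{prop}

\begin{proof}
The group $\Gamma=\{x\in\mathcal{A}\colon xx^*=1\}$ is the product of the full
linear groups, or full isometry groups of the sesquilinear forms, on the $W_i$.
So $|\Gamma:L|=p^{O(n)}$, and it suffices to work in $\Gamma$.

Put $A=A(U)$. If $g\in\Iso_\Gamma(U,U')$, then the left $A$-module
$\{x\in\mathcal{A}\colon Ux\leq U',\ U'x^*\leq U\}$ equals $Ag$. Test whether this
module is free of rank one, and find a generator $x$ \cite{BL}. If there is none,
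or if $s=xx^*\in A$ is not a unit, the transporter is empty. Otherwise it is
$\{z\in A^\times\colon zsz^*=1\}x$.

Compute the radical $J$ and the simple factors of $A/J$ \cite{Ronyai}. Modulo $J$,
the equation $zsz^*=1$ is solved immediately on pairs of factors exchanged by $*$.
On any other factor it asks for the isometries between two nondegenerate reflexive
forms over a finite field, and these are given by the usual normal forms. (For
$p=2$, a non-alternating symmetric form has an orthonormal basis, and its group is
a symplectic group or a vector stabiliser in one.)

Now descend a maximal chain of $*$-ideals in $J$. Let $I>I'$ be consecutive terms.
Then $JI+IJ\leq I'$, and $Y=I/I'$ is a sum of at most two simple $A/J$-bimodules.
Having solved the equation modulo $I$, we may assume $s\equiv1\pmod I$. The group
$\{z\colon zz^*\equiv1\pmod I\}$ acts on the symmetric elements of $1+Y$, and its
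normal subgroup $1+I$ acts as the translations by $u+u^*$, $u\in Y$.

Let $1=\sum e_i$ in $A/J$, with the $e_i$ primitive and orthogonal. Then
$Y=\bigoplus e_iYe_j^*$, and $*$ exchanges the terms $(i,j)$ and $(j,i)$. So $1+I$
has at most $\prod_i|e_iYe_i^*|$ orbits. If $F_i$ is the field $e_i(A/J)e_i$, then
$e_iYe_i^*$ is a sum of at most two simple $F_i\otimes_{\F_p}F_i$-modules, and so
has dimension at most $2\dim F_i$. Since $\sum\dim F_i\leq\dim\W$, there are at most
$p^{4n}$ orbits. The orbit algorithm now solves the equation modulo $I'$.
\end{proof}

\section{Functions with long orbits}\label{sec:core}

This section is devoted to the following result.

\begin{thm}\label{thm:core}
Let a frame $L$ act on a set $\Omega$ with $|\Omega|\leq p^{nR^a}$, and let $f,g$
be functions on $\Omega$. If $|f^L|>p^{n^{3/2}}$, then one can feasibly construct
a $b$-reduction of $\Iso_L(f,g)$.
\end{thm}

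We first give the algorithm, and then show that it can fail only if $f^L$ is short.
Set
\[
 K=R^{b+9},\quad M=K^4,\quad D=n/R^9,\quad k_0=\lceil 8n/M\rceil,\quad k=3Kk_0.
\]
Thus $K$ and $M$ are small, $Kk=O(n/R^{18})=o(D)$, and every summand has dimension
much larger than $D$.

\subsection{Canonical lists}
Colour the tuples of at most $k$ vectors from $\W$. Initially, $y$ and $y'$ have
the same colour if some $\ell\in L$ has $y^\ell=y'$ and $f(\omega^\ell)=f(\omega)$
for all $\omega$ fixed by $L_y$. Refine until the colour of a tuple determines
both the colours of the tuples obtained by permuting, deleting or repeating
entries, and the number of its extensions of each colour. Carry out the same
process for $g$, with common names for the colours. This is feasible, and elements
of $\Iso_L(f,g)$ preserve colours.

The {\em class of $x$ over $y$} is the set of tuples $x'$ such that $(y,x')$ has
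the colour of $(y,x)$. It lies in $x^{L_y}$. The size of the class of $(x,z)$ over
$y$ is the product of the sizes of the classes of $x$ over $y$ and of $z$ over
$(y,x)$. A union of classes over $y$ is {\em definable over $y$}. Definable
relations include the $L$-invariant ones, such as addition. Within the limit of $k$
entries they are closed under Boolean operations and under conditions on numbers of
extensions. We write $|y|$ for the length of $y$.

Form the following lists:
\begin{enumerate}[(a)]
\item for each colour, the tuples of that colour;
\item for each colour of tuples $(y,x)$ with $x\in\W^2$, and each integer
$1\leq t\leq k$, the subspaces of $\W^2$ that are $t$-close to the class of $x$
over $y$ for some $(y,x)$ of that colour.
\end{enumerate}
By Lemma~\ref{lem:list} this is feasible, and a list in (b) has size
$p^{O(n(|y|+t))}$. Suppose that a member $U$ of some list $\mathcal{F}$ satisfies
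\[
 |U^L|\geq(p^{nR^b}|\mathcal{F}|)^R.
\]
Let $\mathcal{F}'$ be the corresponding list for $g$. If
$|\mathcal{F}'|\neq|\mathcal{F}|$, then $\Iso_L(f,g)$ is empty. Otherwise the
nonempty transporters $\Iso_L(U,U')$, $U'\in\mathcal{F}'$, form a $b$-reduction.
Proposition~\ref{prop:adjoint} makes both the test and the construction feasible.

{\em For the rest of this section we assume that no such $U$ exists.}
Lemma~\ref{lem:index} then gives the following.
\begin{enumerate}[(F1)]
\item If at most $p^{ns}$ tuples have the colour of $y$, where $s\leq2k$, then the
entries of $y$ span a space of dimension at most $R^8(R^b+s)$.
\item A subspace of $\W^2$ that is $t$-close to a class over $y$, for an integer
$1\leq t\leq k$, is invariant under a natural subgroup of defect at most $K(|y|+t)$.
\end{enumerate}

\subsection{A closure operator}
For $|y|\leq k_0$, let $\cl(y)\subseteq\W$ be the union of the classes over $y$ of
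size at most $p^D$.

\begin{lemma}\label{lem:closure}
The set $\cl(y)$ is a $\C$-submodule containing the entries of $y$, and its
dimension $d(y)$ is at most $K(|y|+1)$. If $|y|+|x|\leq k_0$, then
$\cl(y)\leq\cl(y,x)$, with equality when the entries of $x$ lie in $\cl(y)$.
\end{lemma}

\begin{proof}
Suppose $z_1,\dots,z_e\in\cl(y)$ are independent, with $e=K(|y|+1)$. At most
$p^{2n|y|+eD}$ tuples have the colour of $(y,z_1,\dots,z_e)$. So (F1) gives
$e\leq R^8(R^b+2|y|)+e/R$, which is false. This bounds the span of $\cl(y)$, and
shows that each class in $\cl(y)$ in fact has size at most $p^{D/2}$.

The class of $z+z'$ is an image of the class of $(z,z')$, and for $\rho\in\C$ the
class of $z\rho$ is an image of that of $z$. Hence $\cl(y)$ is a submodule. If
$x\in\cl(y)$ and $z\in\cl(y,x)$, the class of $(x,z)$ over $y$ has size at most
$p^D$, so $z\in\cl(y)$. For longer $x$, remove entries one at a time. The other
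assertions are clear.
\end{proof}

Slow growth of the closure forces many coincidences among differences.

\begin{lemma}\label{lem:collision}
Let $t,\gamma,j$ be small positive integers and $|y|\leq k_0/2$. Suppose that
$d(y,x)\leq d(y)+\gamma|x|$ whenever $|x|\leq k_0/2$. Let $Z$ be an affine subspace
of $\W$ of dimension at least $D/4$, let $B\subseteq Z$ have density at least
$p^{-t}$, and let $F$ be any map on $B$ with $F(v)\in\cl(y,v)^j$. Then at least
$p^{-O(t+\gamma j)}|Z|^2$ pairs $(v,v')\in B^2$ satisfy
\begin{equation}\label{eq:good}
 v\notin\cl(y,\,v-v',\,F(v)-F(v')).
\end{equation}
\end{lemma}

\begin{proof}
Put $r=2t+6\gamma j+10$. Choose $x_0,\dots,x_{2r}\in Z$ independently at random, and
let $S_i=\cl(y,x_0,\dots,x_i)$. For some $i$ with $r\leq i<2r$, the mean of
$\dim S_{i+1}/S_i$ is at most $3\gamma$. For $c\in\F_p^i$ put
\[
 v_c=x_{i+1}+\sum_{l=1}^ic_l(x_l-x_0).
\]
These points are uniform and pairwise independent in $Z$, and $\dim S_i=o(D)$. By
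the inequalities of Markov and Chebyshev, with probability at least $1/4$ all of
the following hold: $\dim S_{i+1}/S_i\leq6\gamma$; $x_{i+1}\notin S_i$; and
$v_c\in B$ for at least $p^{i-t}/2$ indices $c$.

In that event the values $F(v_c)$ lie in $S_{i+1}^j$, and so in at most
$p^{6\gamma j}$ cosets of $S_i^j$. At least $p^{2i-2t-6\gamma j}/4$ pairs $(c,c')$
therefore have $F(v_c)-F(v_{c'})\in S_i^j$, and at most half of these have $c=c'$.
For such pairs the closure in \eqref{eq:good} lies in $S_i$, whereas
$v_c\notin S_i$. Take expectations, recalling that $(v_c,v_{c'})$ is uniform in
$Z^2$ for $c\neq c'$.
\end{proof}

\subsection{Classes outside the closure}
We show next that there are no classes of intermediate size.

\begin{prop}\label{prop:dense}
There is a small $\tau$ such that, for every summand $W$ and every $y$ with
$|y|\leq k_0$, each class in $W\setminus\cl(y)$ over $y$ has size at least
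$p^{-\tau(|y|+1)}|W|$.
\end{prop}

\begin{proof}
Consider all $y$ with $|y|\leq k_0$ and all classes $C\subseteq W\setminus\cl(y)$
over $y$. Let $A$ be the image of $C$ in $\W/\cl(y)$, and put $\alpha=\log|A|$.
Choose $(y,C)$ to maximise
\[
 \Psi(y,C)=d(y)-\alpha-M|y|.
\]
It suffices to prove that this maximum exceeds $-\dim W$ by at most a small amount.
Comparison with the empty tuple gives $|y|\leq3n/M\leq k_0/2$. Also
$\alpha\geq D-d(y)\geq D/2$.

Let $|x|\leq k_0/2$. As $|C|>p^D$, the set $C$ contains classes over $(y,x)$ outside
$\cl(y,x)$. Comparing $(y,C)$ with any one of them gives $d(y,x)\leq d(y)+M|x|$, and
shows that its image in $A$ has size at least $p^{\alpha-M|x|}$. Call a subset of
the quotient definable if its preimage is, and use arbitrary lifts as parameters.
We have shown:
\begin{itemize}
\item[$(*)$] a subset of $A$ definable over $(y,x)$ either lies in
$\cl(y,x)/\cl(y)$, and so has size at most $p^{M|x|}$, or has size at least
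$p^{\alpha-M|x|}$.
\end{itemize}

{\em Step 1: the sizes of sumsets.} Let $j\leq2R^9+2$, and let $X\subseteq A^j$ be
nonempty and definable over $y$ and one further vector. Split $X$ into two definable
parts according to the alternative in $(*)$ that holds for the fibre in the last
coordinate. Project, and repeat. This shows that $\log|X|$ is within $O(Mj^2)$ of an
integer multiple of $\alpha$.

This applies to each fibre of the addition map $A^j\to jA$. Partition $jA$ into at
most $j+1$ definable parts according to the resulting multiple, and apply it again
to the preimage of each part. We find that $\log|jA|$ is within a small $\eta$ of
$i(j)\alpha$, for an integer $i(j)$. Now $i(1)=1$ and $i(j)\leq i(j+1)\leq i(j)+1$,
while $\log|jA|\leq n$. So for some small $j$ we have $i(j)=i(j+1)=j$, whence
\[
 |jA|\geq p^{-\eta}|A|^j,\qquad |jA+A|\leq p^{2\eta}|jA|.
\]

{\em Step 2: the energy of $A$.} By Theorem~\ref{thm:additive}(i),
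$|jA+jA|\leq p^{4j\eta}|jA|$. At least half the elements of $jA$ have at most
$2p^\eta$ representations as a sum of $j$ elements of $A$. Apply
Theorem~\ref{thm:additive}(ii) to these elements. We obtain a set $B$ of them, lying
in an affine subspace $Z$, with $|B|\geq p^{-t}\max(|A|^j,|Z|)$ and $t$ small.

For $v\in B$ choose a representation $F(v)=(a_1,\dots,a_j)$. The set of all terms
occurring in representations of $v$ is definable over $(y,v)$ and has size at most
$2jp^\eta$. By $(*)$ it lies in $\cl(y,v)/\cl(y)$. So Lemma~\ref{lem:collision}
applies, with $\gamma=M$, after lifting $B$, $Z$ and $F$ to $\W$.

Suppose $(v,v')$ satisfies \eqref{eq:good}, and write $F(v')=(a'_1,\dots,a'_j)$.
Since $v=\sum a_i$, some $a_i$ lies outside $\cl(y,a_i-a_i')/\cl(y)$. By $(*)$,
\[
 |A\cap(A+a_i-a_i')|\geq p^{-M}|A|.
\]
The map $F$ is injective, and its image has density at least $p^{-t}$ in $A^j$.
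Hence, for some $i$, at least $p^{-O(t+Mj)}|A|^2$ pairs $(a_i,a_i')$ arise in this
way. So the energy of $A$ is at least $p^{-O(t+Mj)}|A|^3$.

{\em Step 3: the density of $A$.} By Theorem~\ref{thm:additive}(ii), some subspace of
the image of $W$ is $t'$-close to $A$, with $t'$ a small integer. Let $U\leq W$ be
its preimage. The fibres of $C\to A$ have equal size, because $C$ is a class. So $U$
is $(t'+d(y))$-close to $C$. By (F2) and (N2), either the dimension or the
codimension of $U$ is at most
\[
 K(|y|+t'+d(y))=O(K^2(|y|+t'))=o(D).
\]
As $\dim U\geq\alpha-t'$, it is the codimension. Since $\alpha\geq\dim U-d(y)-t'$,
\[
 \Psi(y,C)\leq-\dim W+O(K^2(|y|+t'))-M|y|\leq-\dim W+O(K^2t').\qedhere
\]
\end{proof}

We can now identify the closure with the span over $\C$.

\begin{prop}\label{prop:linear}
If $|y|$ is small, then $\cl(y)$ is the $\C$-module generated by $\cl(\emptyset)$
and the entries of $y$.
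\end{prop}

\begin{proof}
The projections onto summands lie in $\C$. By Lemma~\ref{lem:closure} and induction,
it suffices to take summands $W,W'$, a vector $x\in W\setminus\cl(y)$ and a vector
$z\in W'\cap\cl(y,x)$, and to prove that $z\in x\C+\cl(y)$.

Let $G$ be the class of $(x,z)$ over $y$, and $B$ its projection to $W$. For a small
$t$, the set $B$ has density at least $p^{-t}$ by Proposition~\ref{prop:dense}, and
the fibres of $G\to B$ have size at most $p^t$. Choose $F$ with $(v,F(v))\in G$ for
$v\in B$, and apply Lemma~\ref{lem:collision} with $Z=W$ and $\gamma=K(|y|+2)$.

If $(v,v')$ satisfies \eqref{eq:good}, put $h=(v-v',F(v)-F(v'))$. The projection of
$G\cap(G+h)$ to $W$ is definable over $(y,h)$ and contains $v\notin\cl(y,h)$. It
therefore has density at least $p^{-\tau(|y|+3)}$. It follows that $G$ has energy at
least $p^{-s}|G|^3$ with $s$ small. So some $U\leq W\oplus W'$ is $O(s)$-close to $G$.

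By (F2), $U$ is invariant under a natural subgroup $L'$ of small defect. The
submodule $U_0=U\cap([W,L']\oplus[W',L'])$ has small codimension in $U$, so it is
nonzero. It does not contain $0\oplus[W',L']$, for otherwise $G$ would have density at
most $p^t/|[W',L']|$ in every coset of $U$. By (N2), $U_0$ lies in the graph of some
$\rho\in\C$. Thus the map $(v,w)\mapsto w-v\rho$ is constant on a proportion
$p^{-s'}$ of $G$, with $s'$ small. Its fibres in $G$ have equal size, and its image is
the class of $z-x\rho$. That class has size at most $p^{s'}$, so $z-x\rho\in\cl(y)$.
\end{proof}

Let $y_0$ be a basis of $\cl(\emptyset)$, so that $|y_0|\leq K$.

\begin{prop}\label{prop:orbits}
If $y$ extends $y_0$ and $|y|$ is small, then the classes over $y$ in a summand $W$
are the orbits of $L_y$.
\end{prop}

\begin{proof}
By Proposition~\ref{prop:linear}, $L_y$ fixes $\cl(y)$ pointwise. Suppose that an
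orbit $O\subseteq W$ contains several classes. Then $O$ misses $\cl(y)$. Let $A$ be a
smallest class in $O$, and put $\alpha=|A|/|O|\leq1/2$ and $\phi=1_A-\alpha1_O$.
Writing $\mu$ for density in $W$, we have $\mu(A)\geq p^{-\tau(|y|+1)}$.

We first bound $\|\phi\|_{U^3}$ from below. Choose a small integer $r$ such that
$2^{-r^2}\leq\delta/2$, where $\delta=p^{-\tau(|y|+2r+1)}$. For $u,v\in W^r$ put
\[
 A_{uv}=\{x\in W\colon x+u_i+v_j\in A\text{ for all }i,j\},
\]
and define $O_{uv}$ likewise. For $e=1,2$,
\begin{equation}\label{eq:count}
 \bigl|\E_{u,v}\,\mu(A_{uv})^e-\alpha^{er^2}\E_{u,v}\,\mu(O_{uv})^e\bigr|
 \leq er^2\|\phi\|_{U^3}.
\end{equation}
To see this, expand the first term as an average of $er^2$ factors
$1_A(x_l+u_i+v_j)$, and replace them one at a time by $\alpha1_O$. In each error term,
every factor other than $\phi(x_l+u_i+v_j)$ omits one of $x_l,u_i,v_j$. Three
applications of the Cauchy--Schwarz inequality bound that term by $\|\phi\|_{U^3}$.

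The set $A_{uv}$ is definable over $(y,u,v)$. By Proposition~\ref{prop:dense}, its
density is at least $\delta$ or at most $\nu=p^D/|W|$. Hence
$\E\,\mu(A_{uv})^2\geq\delta\,\E\,\mu(A_{uv})-\nu$. Also
$\E\,\mu(O_{uv})^2\leq\E\,\mu(O_{uv})$, and $\E\,\mu(O_{uv})\geq\mu(O)^{r^2}$ by two
applications of Jensen's inequality. Now \eqref{eq:count} gives
\[
 3r^2\|\phi\|_{U^3}+\nu\;\geq\;(\delta-\alpha^{r^2})\,\alpha^{r^2}\E\,\mu(O_{uv})
 \;\geq\;\tfrac12\delta\,\mu(A)^{r^2}.
\]
The term $\nu$ is negligible. By Theorem~\ref{thm:additive}(iii), there is a
polynomial $Q$ of degree at most $2$ such that $\kappa=|\E\,\phi\,\zeta^Q|$ has
$\log(1/\kappa)$ small.

Let $\beta\colon W\to W^*$ be the polar map of $Q$. Squaring gives
\[
 \kappa^2\leq\E_h\bigl|\E_x\,\phi(x+h)\phi(x)\zeta^{(h\beta)(x)}\bigr|.
\]
So, for at least a proportion $\kappa^2/2$ of the vectors $h$, the function
$x\mapsto\phi(x+h)\phi(x)$ has a Fourier coefficient of modulus at least $\kappa^2/2$
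at $h\beta$. The set of such frequencies is definable over $(y,h)$, and by Parseval's
identity it has size at most $4\kappa^{-4}$. For these $h$, therefore,
$h\beta\in\cl(y,h)=h\C+\cl(y)$.

Both $\C$ and $\cl(y)$ have small dimension. So, for some $\rho\in\C$, the linear map
$\beta-\rho$ is constant on a proportion $p^{-s}$ of $W$ with $s$ small, and hence has
rank at most $s$. As $L$ fixes $\rho$, the $L$-orbit of $\beta$ is short, and so is that
of $Q$. By Lemma~\ref{lem:index}, $Q$ is fixed by a natural subgroup $L'$ of small defect.

Put $T=C_W(L')$. By (N3), on $O\setminus T$ the function $\zeta^Q$ depends only on the
projection to $T$. It agrees there with a combination of $|T|$ characters whose
coefficients have modulus at most $1$. Hence $\phi$ has a Fourier coefficient of modulus
at least $\kappa/(2|T|)$, at $\xi\in W^*$ say. By Parseval's identity again,
$\xi\in\cl(y)$. So $L_y$ fixes $\xi$, and $\xi$ is constant on $O$. But $\phi$ is
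supported on $O$ and has mean zero, so this coefficient vanishes, a contradiction.
\end{proof}

\noindent{\bf Proof of Theorem~\ref{thm:core}.}
Suppose that the algorithm fails, and let $\omega\in\Omega$. By Lemma~\ref{lem:index}
and (N1), there is a tuple $x$ of small length, with entries in summands, such that
$L_x$ fixes $\omega$. Apply Proposition~\ref{prop:orbits} to the entries in turn and
multiply the sizes. This shows that the class of $x$ over $y_0$ is its whole
$L_{y_0}$-orbit.

So, for $\ell\in L_{y_0}$, the tuples $x$ and $x^\ell$ have the same initial colour.
Thus some $\ell'\in L_x\ell$ has $f(\omega)=f(\omega^{\ell'})=f(\omega^\ell)$. It
follows that $L_{y_0}$ fixes $f$, and $|f^L|\leq p^{2nK}$, contrary to hypothesis.
\hfill$\Box$

\section{Lifting through the radical}\label{sec:radical}

We now pass from frames to framed groups. The difficulty is that the normal
$p$-subgroup leaves us with functions defined only modulo a space of translations.

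\subsection{Submodules of low codimension}
The following lemma removes that ambiguity. Products of differences with disjoint
supports play a similar role in the theory of FI-modules \cite{CE}.

\begin{lemma}\label{lem:modules}
Let $Y=\bigoplus_{\delta\in\Delta}Y_\delta$ be an $\F_pL$-module whose terms are permuted
by the frame $L$, with $|\Delta|\leq p^{nR^a}$ and $\dim Y_\delta\leq n^2$. Let $N$ be a
submodule of codimension at most $n^2$. Then one can feasibly construct a chain of
submodules $0=N_0<\dots<N_l=N$, and for each factor a basis of vectors with short orbits.
\end{lemma}

\begin{proof}
Split off, in total, $j$ subspaces of degree $8$ from the spaces $W_i$, orthogonally
where there is a form. Their classical groups $S_1,\dots,S_j$ are perfect. They commute
with each other and with the complementary natural subgroup. For a $p'$-element $z$, put
$e(z)=1-|z|^{-1}\sum_{g\in\langle z\rangle}g$. This idempotent kills exactly the vectors
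fixed by $z$. Call $e(z_1)\cdots e(z_j)$, for $p'$-elements $z_i\in S_i$, a
{\em $j$-product}. Let $\mathcal{I}$ be the set of all $j$-products for
$j=\lfloor2\log_2n\rfloor+1$. Each has a short orbit under conjugation. We make two claims.

(i) {\em $\mathcal{I}$ kills every module of dimension at most $n^2$.} If a $j$-product
acts as a nonzero map, then, being idempotent, it does so on some composition factor for
$S_1\times\dots\times S_j$ over $\overline{\F}_p$. This factor is a tensor product of $j$
nontrivial irreducible modules for perfect groups, so its dimension is at least $2^j$.

(ii) {\em A nonzero module $X$ killed by $\mathcal{I}$ has a nonzero vector with a short
orbit.} Take the largest $j'<j$, possibly $0$, for which some $j'$-product $e$ has
$Xe\neq0$, and let $L'$ be the complementary natural subgroup. By maximality, $Xe$ is
fixed pointwise by every $p'$-element of every such subgroup of degree $8$ in $L'$. These
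elements generate $L'$, since its factors are quasisimple.

Now let $X$ be spanned by vectors $x$ with short orbits, and let $X'\neq0$ be a submodule
of codimension at most $n^2$. By (i), the vectors $xe$ with $e\in\mathcal{I}$ lie in $X'$,
and they have short orbits. If they all vanish, then (ii) applies to $X'$. Either way,
$X'$ has a nonzero vector with a short orbit. Factor out the submodule it generates and
repeat. The bound on the orbits does not grow, so $X'$ has a chain of the required kind.

The stabiliser $L_\delta$ contains a natural subgroup of small defect. By (i) and (ii) for
that subgroup, each $L_\delta$-composition factor of $Y_\delta$ is generated by a vector with
a short orbit. Inducing to $L$ gives a chain of the required kind for $Y$. Intersect it with
$N$, and refine each factor by the previous paragraph.

It follows that every nonzero quotient of $N$ has a nonzero vector with a short orbit. By
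Lemma~\ref{lem:index}, one is found by computing the fixed spaces of all natural subgroups
of small defect. So the chain can be constructed greedily.
\end{proof}

\subsection{Transporting sections}
Let $H$ be framed, with kernel $P$. An {\em invariant} is an $H$-equivariant map $\theta$ to
an $H$-set in which $P$-transporters can be feasibly constructed. The {\em length} of
$\theta(x)$ is the number of $P$-orbits in $\theta(x)^H$.

\begin{lemma}\label{lem:tower}
Let $\theta_0,\dots,\theta_l$ be a short list of invariants. Suppose that $\theta_0$ is
constant, and that $\theta_l(x)$ has length greater than $p^{cn^{3/2}}$, where $c\in\{2,3\}$.
Then finding a $b$-reduction of $\Iso_H(x,x')$ reduces feasibly to finding $b'$-reductions of
$\Iso_{H_0}(\theta_i(x),\theta_i(x''))$ for a short list of $x''$. Here $b'$ is an absolute
constant, $i\geq1$, and
\begin{enumerate}[(i)]
\item $H_0\leq H$ is framed with kernel $H_0\cap P$, and fixes
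$\theta_{i-1}(x)=\theta_{i-1}(x'')$;
\item $\theta_i(x)$ has length greater than $p^{(c-1)n^{3/2}}$ for $H_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Use the orbit algorithm to find the first $i$ for which $\theta_i(x)$ has length greater than
$p^{cn^{3/2}}$, and to construct $\Iso_H(\theta_{i-1}(x),\theta_{i-1}(x'))$. If this is empty,
or is a coset $H_1h$ with $|H:H_1|\geq p^{nR^{b+1}}$, then we have a $b$-reduction. Otherwise
the image of $H_1$ in the frame contains a natural subgroup of small defect, which we find by
search. Let $H_0$ be its preimage in $H_1$. This has short index in $H$, which gives (ii).
Split $H_1h$ into cosets $H_0h'$, and take $x''=(x')^{h'^{-1}}$.
\end{proof}

\begin{prop}\label{prop:sections}
Let $H$ be framed, with kernel $P$ of order at most $p^{n^2}$. Let $\Omega\to\Delta$ be a
surjection of $H$-sets, where $|\Omega|\leq p^{nR^a}$ and $P$ acts trivially on $\Delta$.
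Given sections $\sigma,\sigma'\colon\Delta\to\Omega$, one can feasibly construct either
$\Iso_H(\sigma,\sigma')$ or a $b$-reduction of it.
\end{prop}

\begin{proof}
Let $P=P_1\geq\dots\geq P_l=1$, where $P_{i+1}=[P_i,P]P_i^p$. Let $\theta_0$ be constant, and
let $\theta_i(\sigma)$ be the induced section of $\Omega/P_i\to\Delta$. These are invariants:
as $P$ is trivial on $\Delta$, its transporters are pointwise transporters. If
$\sigma=\theta_l(\sigma)$ has length at most $p^{3n^{3/2}}$, use the orbit algorithm. Otherwise
apply Lemma~\ref{lem:tower} with $c=3$, obtaining $H_0$, $i$ and sections $\sigma''$. Write $L_0$
for the frame of $H_0$.

If $i=1$, then $\theta_1(\sigma)$ and $\theta_1(\sigma'')$ may be regarded as subsets of the
$L_0$-set $\Omega/P$, and Theorem~\ref{thm:core} applies.

Suppose $i>1$. For $\delta\in\Delta$, let $E_\delta$ be the set of $P_i$-orbits in
$\sigma(\delta)^{P_{i-1}}$. The elementary abelian group $P_{i-1}/P_i$ is transitive on
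$E_\delta$, and makes it an affine space of dimension at most $n^2$. Since $H_0$ fixes
$\theta_{i-1}(\sigma)$, it acts affinely on $E=\prod_\delta E_\delta$. This space contains
$x=\theta_i(\sigma)$ and $x'=\theta_i(\sigma'')$. The group $H_0\cap P$ preserves each $E_\delta$
and centralises $P_{i-1}/P_i$. So it acts on $E$ as a space $T$ of translations, with
$\dim T\leq n^2$.

The dual of the space of all translations of $E$ is an $L_0$-module $\bigoplus Y_\delta$, and the
annihilator $N$ of $T$ has codimension at most $n^2$. Take the chain $(N_j)$ of
Lemma~\ref{lem:modules}, and let $\psi_j\colon E\to E/N_j^\perp$ be the quotient maps. These are
invariants for $H_0$, since $H_0\cap P$ acts trivially on their images. The first is constant. The
last maps onto $E/T$, so its value at $x$ has length greater than $p^{2n^{3/2}}$.

Apply Lemma~\ref{lem:tower} again, with $c=2$. We are left with a natural subgroup $L_1$ of $L_0$,
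acting affinely on a fibre $E'$ of $E/N_j^\perp\to E/N_{j-1}^\perp$, and two points of $E'$. The
first has an orbit of size greater than $p^{n^{3/2}}$. The linear parts of the affine functions on
$E'$ form $N_j/N_{j-1}$, which has a basis of vectors with short orbits. Let $\Omega'$ be the set of
all affine functions on $E'$ whose linear part lies in one of these orbits. It is an $L_1$-set of
size at most $p^{ns}$ with $s$ small. Evaluation embeds $E'$ equivariantly in the set of functions on
$\Omega'$, and Theorem~\ref{thm:core} applies.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main2}}
The algorithm is recursive. A call consists of a subgroup $H$ of the given group, an $H$-invariant
subset $X$ of the given set, and functions $f,g$ on $X$. The values of $n$ and $R$ and the module
$V=\F_p^n$ stay fixed. A call on a coset is turned into a call on its subgroup by translating $g$.
If $|X|=1$, compare values. Otherwise proceed as follows.

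\begin{enumerate}[(1)]
\item If $H$ is intransitive on $X$, treat its orbits in succession, passing the coset found for each
orbit to the next, and stop.

\item If $V$ has a thin factor $S$, recurse on the cosets of the kernel of $H$ on $S$, and stop.

\item Choose a system $\Delta$ of at least two blocks on which $H$ is primitive. For all
$\delta,\delta'\in\Delta$, construct the stabiliser of $f|_\delta$ and the transporter from $f|_\delta$
to $g|_{\delta'}$. This takes at most $2|\Delta|^2$ calls on pairs $(H_\delta,\delta)$. If some
$f|_\delta$ has an $H$-orbit of size at least $p^{2nR}$, then its at most $p^n$ transporters form a
$0$-reduction. In that case recurse on them, and stop.

\item Let $\Omega$ be the union of the $H$-orbits of the $f|_\delta$, so $|\Omega|\leq p^{nR^2}$. Map
each member of $\Omega$ to its domain in $\Delta$. If some $g|_\delta$ is not in $\Omega$, the answer is
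empty. Otherwise $f$ and $g$ are sections of $\Omega\to\Delta$.

Take the framed subgroup of Lemma~\ref{lem:frame}. By primitivity, $O_p(H)$ induces a trivial or a
regular group on $\Delta$. In the second case pass to the stabiliser of a block, which maps onto the
same frame. We now have a framed subgroup of index at most $p^{nR+n}$ whose kernel is trivial on
$\Delta$. Apply Proposition~\ref{prop:sections}, with $b=2$, to each of its cosets. The reductions
returned satisfy \eqref{eq:reduction} jointly, with $b=0$. Recurse on their members.
\end{enumerate}
In (2)--(4), the answer is the union of the transporters found. Correctness follows from the definition
of a reduction, and the work in each call, apart from recursion, is feasible.

It remains to count the calls. Let $\nu(H)$ be the total dimension of the nontrivial composition factors
of $V$. It does not increase on passing to a subgroup. We claim, by induction on $|X|+|H|$, that the number
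of calls is at most
\[
 \Phi=p^{2n\nu(H)/R}\,|H|^{1/R}\,|X|^5 .
\]
In (1) this follows from $1+\sum|X_i|^5\leq|X|^5$, where the $X_i$ are the orbits. In (2) there are at most
$p^{(n/R)\dim S}$ cosets, and $\nu$ falls by at least $\dim S$. So the count is at most $1+p^{-n/R}\Phi$. In
(3) and (4) it is at most
\[
 1+2|\Delta|^{-3}\Phi+p^{-n}\Phi .
\]
As $\Phi\geq32$ when $|X|\geq2$, the claim follows. Finally, $\Phi\leq p^{3n^2/R+5n}$, so the total time is
$p^{O(n^2/R)}=p^{O(n^{2-\varepsilon})}$.\hfill$\Box$

\section{Applications}

We close with three consequences, in each of which the characteristic is fixed.

\subsection{Vectorial functions}
Two maps $\F_p^n\to\F_p^m$ are {\em CCZ-equivalent} if an element of $\AGL(n+m,p)$ carries the graph of
one to the graph of the other. Linear, affine and extended affine equivalence are obtained by restricting to
block diagonal or block triangular subgroups. Apply Theorem~\ref{thm:main1} to the indicator functions of the
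graphs. Each of these relations is then decided, and the corresponding automorphism group constructed, in time
$p^{O((n+m)^{2-\varepsilon})}$. The maps need not be invertible or of low degree.

\subsection{Equivalence of linear codes}
Let a code of dimension $k$ and length $\ell$ over $\F_q$ be given by a generator matrix. Record, for each
projective point of $\F_q^k$, the number of columns that span it. Two codes of the same length are monomially
equivalent if, and only if, these functions are equivalent under $\GL(k,q)$. Permutation and semilinear
equivalence are treated in the same way. For fixed $q$, all three are therefore decided in time
$q^{O(k^{2-\varepsilon})}\ell^{O(1)}$. For long codes this improves on the $2^{O(\ell)}$ bound of \cite{BCGQ}
and on enumeration of ordered bases among the columns. Taking $q=2$ gives an isomorphism test, with the same
bound, for binary matroids of rank $k$ given by matrices.

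\subsection{Coloured $p$-groups}
If $G$ has order $N=p^n$, then $\Aut(G)$ has order at most $p^{n^2}$, and the kernel of its action on the
Frattini quotient is a $p$-group. Given generators for $\Aut(G)$, Theorem~\ref{thm:main2} decides in time
$N^{O((\log N)^{1-\varepsilon})}$ whether an automorphism carries one colouring of $G$ to another. With the
algorithm of Qiao and Zhang, which constructs all isomorphisms between two groups \cite[Section 2]{ZWZ}, this
bounds the cost of testing isomorphism of arbitrarily coloured $p$-groups.

\medskip
The constant $\varepsilon$ given by our proof is very small, and the algorithm is not intended for practical
use. We do not know whether affine equivalence can be decided in time polynomial in the length of the tables.

\begin{thebibliography}{GGMT2}

\bibitem[Bab]{Babai} L. Babai, \emph{Graph isomorphism in quasipolynomial time}, STOC 2016, 684--697.

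\bibitem[BCGQ]{BCGQ} L. Babai, P. Codenotti, J. A. Grochow and Y. Qiao, \emph{Code equivalence and group
isomorphism}, SODA 2011, 1395--1408.

\bibitem[BDBP]{BDBP} A. Biryukov, C. De Canni\`ere, A. Braeken and B. Preneel, \emph{A toolbox for
cryptanalysis: linear and affine equivalence algorithms}, EUROCRYPT 2003, 33--50.

\bibitem[BL]{BL} P. A. Brooksbank and E. M. Luks, \emph{Testing isomorphism of modules}, J. Algebra
\textbf{320} (2008), 4020--4029.

\bibitem[BW1]{BWisom} P. A. Brooksbank and J. B. Wilson, \emph{Computing isometry groups of Hermitian maps},
Trans. Amer. Math. Soc. \textbf{364} (2012), 1975--1996.

\bibitem[BW2]{BW} P. A. Brooksbank and J. B. Wilson, \emph{Groups acting on tensor products}, J. Pure Appl.
Algebra \textbf{218} (2014), 405--416.

\bibitem[CH]{CH} G. Cherlin and E. Hrushovski, \emph{Finite structures with few types}, Princeton University
Press, 2003.

\bibitem[CE]{CE} T. Church and J. S. Ellenberg, \emph{Homology of FI-modules}, Geom. Topol. \textbf{21}
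(2017), 2373--2418.

\bibitem[Col]{Collins} M. J. Collins, \emph{Modular analogues of Jordan's theorem for finite linear groups},
J. Reine Angew. Math. \textbf{624} (2008), 143--171.

\bibitem[Din]{Dinur} I. Dinur, \emph{An improved affine equivalence algorithm for random permutations},
EUROCRYPT 2018, 413--442.

\bibitem[GL]{GL} O. Goldreich and L. A. Levin, \emph{A hard-core predicate for all one-way functions},
STOC 1989, 25--32.

\bibitem[GGMT1]{GGMT1} W. T. Gowers, B. Green, F. Manners and T. Tao, \emph{On a conjecture of Marton},
Ann. of Math. \textbf{201} (2025), 515--549.

\bibitem[GGMT2]{GGMT2} W. T. Gowers, B. Green, F. Manners and T. Tao, \emph{Marton's conjecture in abelian
groups with bounded torsion}, arXiv:2404.02244.

\bibitem[IQ]{IQ} G. Ivanyos and Y. Qiao, \emph{Algorithms based on $*$-algebras, and their applications to
isomorphism of polynomials with one secret, group isomorphism, and polynomial identity testing}, SIAM J.
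Comput. \textbf{48} (2019), 926--963.

\bibitem[KaL]{KaL} W. M. Kantor and E. M. Luks, \emph{Computing in quotient groups}, STOC 1990, 524--534.

\bibitem[KL]{KL} P. Kleidman and M. Liebeck, \emph{The subgroup structure of the finite classical groups},
Cambridge University Press, 1990.

\bibitem[Lie]{Liebeck} M. W. Liebeck, \emph{On the orders of maximal subgroups of the finite classical
groups}, Proc. London Math. Soc. \textbf{50} (1985), 426--446.

\bibitem[Luk1]{Luks82} E. M. Luks, \emph{Isomorphism of graphs of bounded valence can be tested in polynomial
time}, J. Comput. System Sci. \textbf{25} (1982), 42--65.

\bibitem[Luk2]{Luks99} E. M. Luks, \emph{Hypergraph isomorphism and structural equivalence of Boolean
functions}, STOC 1999, 652--658.

\bibitem[R\'on]{Ronyai} L. R\'onyai, \emph{Computing the structure of finite algebras}, J. Symbolic Comput.
\textbf{9} (1990), 355--373.

\bibitem[Ser]{Seress} \'A. Seress, \emph{Permutation group algorithms}, Cambridge University Press, 2003.

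\bibitem[Sun]{Sun} X. Sun, \emph{Faster isomorphism for $p$-groups of class $2$ and exponent $p$}, STOC 2023;
arXiv:2303.15412.

\bibitem[TV]{TV} T. Tao and V. Vu, \emph{Additive combinatorics}, Cambridge University Press, 2006.

\bibitem[ZWZ]{ZWZ} W. Zhang, Z. Wang and J. Zhuang, \emph{On applications of polynomial-time group
isomorphism algorithm}, arXiv:2611.18084.

\end{thebibliography}

\end{document}
```

Typographical correction: in Theorem 2.2(iii), the left side of the inequality should read `|\E\,\phi\,\zeta^{Q}|`.
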